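# The number of irreducible components of the varieties of $n$-dimensional associative and Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove that, over an algebraically closed field of characteristic zero, the varieties of $n$-dimensional associative algebras and of $n$-dimensional Lie algebras have $\exp\Theta(n^{5/2})$ irreducible components. The number of rigid algebras in each of them is $\exp\Theta(n^{5/2})$ as well. The upper bound holds in every characteristic, and the exponent $5/2$ is exact in every characteristic other than $2$. We also apply these results to several subvarieties.*

## Introduction

The geometric classification of a class of algebras asks for the irreducible components of the corresponding variety of structure constants. It also asks for the rigid algebras, whose orbits are open. Kaygorodov and Volkov [11] described the degenerations of all $2$-dimensional algebras and used them to find the components and rigid algebras of subvarieties defined by identities. The components are known for unital associative algebras of dimension at most $5$ [6, 14], for Lie algebras of dimension at most $7$ [3, 12], and for many other classes in small dimensions [10].

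For large $n$ there are two basic questions: how large the components are, and how many there are. Neretin [15] answered the first one asymptotically. The largest families of associative and of Lie algebras depend on $\frac4{27}n^3+O(n^{8/3})$ and $\frac2{27}n^3+O(n^{8/3})$ parameters, respectively.

Much less was known about the second question. For associative algebras, the estimates recorded in the survey [13] place the number of components between $\exp(n)$ and $\exp(n^4)$. For Lie algebras, the standard lower bound is $\exp(n/4)$; see [1, 3]. Bézout's theorem gives the upper bound $2^{n^3}$ in both cases. These results locate the logarithm of the number of components only between $n$ and $n^3$. We determine its order of magnitude.

**Main Theorem.** *There are absolute constants $c,C>0$ with the following property. Let $\mathcal X_n$ be the variety of $n$-dimensional associative algebras, or of $n$-dimensional Lie algebras, over an algebraically closed field of characteristic zero. For all large $n$,*
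$$
\exp(cn^{5/2})\le\#\{\text{rigid algebras in }\mathcal X_n\}\le\#\{\text{irreducible components of }\mathcal X_n\}\le\exp(Cn^{5/2}).
$$
*The upper bound holds in every characteristic. In characteristic $p>2$ the lower bound holds in the form $\exp(n^{5/2-o(1)})$.*

The upper bound is proved in Section 2. In an associative or Lie algebra, multiplication by $ab$ is determined by the multiplications by $a$ and by $b$. The use of this fact for a small set of elements goes back to Sims [18]; see also [2, 15]. We show that every $n$-dimensional algebra has a subspace of codimension $O(\sqrt n)$ whose square lies in the product of two subspaces of dimension $O(\sqrt n)$. A comparable square-root phenomenon for tensor ranks appears in [4]. Roughly speaking, the defining equations are therefore nonlinear in only $O(n^{5/2})$ parameters. A direct count would lose a factor $\log n$ in the exponent, and we remove it by working on a sequence of scales.

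The lower bound occupies Sections 3 and 4. We first find a quadratic system in $m^5$ unknowns with exponentially many simple solutions. It is based on Strassen's degeneration of matrix multiplication to a diagonal tensor [19] or, in positive characteristic, on the graphs of Ruzsa and Szemerédi [17]. We then encode each solution in an algebra of dimension $O(m^2)$. The equations themselves must not deform with the algebra. We ensure this by attaching small modules, in the spirit of one-point extensions [8].

Section 5 contains the consequences for subvarieties.

## 1. Definitions and notation

We fix an algebraically closed field $\mathbf k$ and an $n$-dimensional vector space $V$. The associative structures and the Lie structures on $V$ form closed subsets $\mathrm{Ass}_n$ and $\mathrm{Lie}_n$ of $\mathrm{Hom}(V\otimes V,V)$. The symbol $\mathcal X_n$ stands for either of them. The orbits of $GL(V)$ are the isomorphism classes, and an algebra is *rigid* if its orbit is open.

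We write $\mathrm{irr}$ for the number of irreducible components and $\mathrm{rig}$ for the number of open orbits. Distinct open orbits are dense in distinct components, so $\mathrm{rig}\,\mathcal X_n\le\mathrm{irr}\,\mathcal X_n$. An associative or Lie algebra $A$ with $H^2(A,A)=0$ is rigid [6, 7, 16]. Here $H^*$ denotes Hochschild or Chevalley–Eilenberg cohomology, respectively.

For subspaces $S,T$ of an algebra, $ST$ is the span of the products $st$. We put $R=\mathbf k[\varepsilon]/(\varepsilon^2)$. A solution of a square system of polynomial equations is *simple* if the Jacobian matrix is invertible at it. The only solution over $R$ that reduces to a given simple solution is that solution itself. All constants implied by $O(\cdot)$ are absolute.

## 2. The upper bound

In this section the characteristic is arbitrary. We prove a slightly more general bound than the one stated above.

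**Theorem 2.1.** *For every affine subspace $\mathcal L\subset\mathrm{Hom}(V\otimes V,V)$ one has $\mathrm{irr}(\mathcal X_n\cap\mathcal L)\le\exp O(n^{5/2})$.*

Our counting tool is a weighted form of Bézout's inequality. The weight of a monomial is the sum of the weights of its factors. The weight of a polynomial is the largest weight of its monomials.

**Lemma 2.2.** *Give the coordinates of $\mathbf k^N$ rational weights $w_1,\dots,w_N\in(0,1]$. If $Y\subset\mathbf k^N$ is defined by polynomials of weight at most $1$, then $\mathrm{irr}\,Y\le(N+1)\prod_iw_i^{-1}$.*

*Proof.* Intersect $Y$ with a general affine subspace of codimension $\delta$. Each $\delta$-dimensional component contributes an isolated point that lies on no other component. The added equations have weight at most $1$, and there are $N+1$ values of $\delta$. So it suffices to show that a set $Y$ as in the statement has at most $\prod w_i^{-1}$ isolated points.

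Choose a positive integer $e$ such that all $e_i=ew_i$ are integers. Choose polynomials $f_i$ in one variable, of degree $e_i$ and with nonzero derivative. After adding constants, we may assume that no coordinate of an isolated point of $Y$ is a critical value of any $f_i$.

Put $f=f_1\times\dots\times f_N$. Each isolated point of $Y$ gives $\prod e_i$ isolated points of $f^{-1}(Y)$. The latter set is defined by polynomials of degree at most $e$, so it has at most $e^N$ isolated points. This is Bézout's inequality [5, Example 8.3.1], applied to $N$ general linear combinations of the equations. Hence $Y$ has at most $e^N/\prod e_i=\prod w_i^{-1}$ isolated points. ∎

The next lemma requires no identities.

**Lemma 2.3.** *Let $D$ be an algebra of dimension $d$, and let $t$ be a positive integer.*

1. *If $t^2>d$, there are subspaces $S',S''$ of dimension at most $t$ and a subspace $W$ of codimension at most $2t$ such that $WW\subset S'S''$.*
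2. *For every subspace $C\subset D$ there are a subspace $S\subset D$ of dimension at most $2t$ and a subspace $K\subset C$ with $\dim C/K\le2d/t$ such that $KD+DK\subset CS+SC$.*

*Proof.* We use the following consequence of Cramer's rule. Suppose that a matrix depends polynomially on parameters and attains its maximal rank at some point. Then every kernel vector at that point extends to a kernel vector that depends rationally on the parameters and is regular at that point.

1. Choose $a_1,\dots,a_t,b_1,\dots,b_t\in D$ so that the map $(r_{il})\mapsto\sum r_{il}a_ib_l$ from $\mathbf k^{t\times t}$ to $D$ has the largest possible rank. Let $S'$ and $S''$ be the spans of the $a_i$ and of the $b_l$. Since $t^2>d$, the kernel is nonzero. After renumbering, it contains a vector with $r_{11}=1$. Replace $a_1$ by $a_1+x$ and $b_1$ by $b_1+y$, and extend this vector:
$$
\sum_{i,l}r_{il}(x,y)\,(a_i+\delta_{i1}x)(b_l+\delta_{l1}y)=0 .
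$$
Expand $r$ as a power series, and let $r^{\alpha\beta}$ be its part of bidegree $(\alpha,\beta)$ in $(x,y)$. The part of bidegree $(1,1)$ of the equation gives
$$
xy+x\,L(y)+M(x)\,y\in S'S'',\qquad L(y)=\sum_lr^{01}_{1l}(y)b_l,\quad M(x)=\sum_ir^{10}_{i1}(x)a_i .
$$
The linear maps $L$ and $M$ have rank at most $t$. Take $W=\ker L\cap\ker M$.

2. Choose $s_1,\dots,s_t\in D$ so that the map $(c_i)\mapsto\sum c_is_i$ from $C^t$ to $D$ has the largest possible rank. Let $U$ be its image, and put $K'=\{c\in C\mid cD\subset U\}$. Take a kernel vector $(c_i)$, replace one $s_l$ by $s_l+y$, and extend the vector. The part linear in $y$ shows that $c_ly\in U$. Thus the kernel, which has codimension at most $d$, lies in $(K')^t$. So $\dim C/K'\le d/t$. Repeat the argument in the opposite algebra, intersect the two resulting subspaces of $C$, and let $S$ be spanned by the $2t$ chosen vectors. ∎

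Now put $D=V\oplus V^*$ and $d=2n$. Equip $D$ with the nondegenerate symmetric form $\langle(u,\varphi),(v,\psi)\rangle=\varphi(v)+\psi(u)$. Any multiplication $\mu$ on $V$ extends to a multiplication $\hat\mu$ on $D$ by
$$
\langle(u,\varphi)(v,\psi),(w,\chi)\rangle=\chi(uv)+\varphi(vw)+\psi(wu).
$$
The map $\mu\mapsto\hat\mu$ is linear, and $\langle ab,c\rangle=\langle a,bc\rangle$ for $a,b,c\in D$. If $\mu$ is associative or Lie, then so is $\hat\mu$, which is the split extension by the dual bimodule or by the coadjoint module.

Consequently, $\mu$ is associative if and only if the first identity below holds in $D$. An alternating $\mu$ is Lie if and only if the second one holds:
$$
\langle ab,xy\rangle=\langle bx,ya\rangle,\qquad\qquad\langle ab,xy\rangle=-\langle bx,ay\rangle-\langle xa,by\rangle .\tag{2.1}
$$
Let $*$ denote adjoints with respect to the forms on $D$ and $D\otimes D$. Since $\langle ab,xy\rangle=\langle a\otimes b,\hat\mu^*\hat\mu(x\otimes y)\rangle$, each identity has the form $\ell(\hat\mu^*\hat\mu)=0$ for a fixed linear map $\ell$.

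**Lemma 2.4.** *There are an integer $J=O(\log d)$, disjoint groups of variables $y_0,\dots,y_J,z_1,\dots,z_J$, and polynomial maps $\theta_0(y_0)$, $\nu_j(y_j)$, $\theta_j(y_j,z_j)$ $(1\le j\le J)$ with values in $\mathrm{Hom}(D\otimes D,D)$ that have the following properties.*

1. *The group $y_j$ has $O(2^{-j}d^{5/2})$ variables, and $z_j$ has $O(2^jd^{5/2})$ variables.*
2. *One has $\deg\theta_0\le3$ and $\deg\nu_j\le2$. For $j\ge1$, the map $\theta_j$ has degree at most $2$ in $y_j$ and at most $1$ in $z_j$.*
3. *For every $\mu\in\mathcal X_n$ there are values of the variables and operators $p_0,\dots,p_J\in\mathrm{End}(D)$ such that*
$$
\hat\mu=p_0\hat\mu+\sum_{j=1}^Jp_j\nu_j,\qquad p_j^*\hat\mu=\theta_j\quad(0\le j\le J).\tag{2.2}
$$

*Proof.* Put $t=\lfloor\sqrt d\rfloor+1$ and $\kappa_j=\lfloor2^{1-j}t\rfloor$. Let $J$ be the least index with $\kappa_J=0$. Then $2^J\le4t$. We take $\mu\in\mathcal X_n$ and derive formulas whose shape does not depend on $\mu$.

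Apply Lemma 2.3(1) to $(D,\hat\mu)$. Put $U_0=S'S''$ and $K_0=0$, and choose a complement $C$ of $W$. For $1\le j\le J$, apply Lemma 2.3(2) with $2^jt$ in place of $t$. This gives $S_j$ and $K_j$, and we put $U_j=U_{j-1}+CS_j+S_jC$.

For $0\le j\le J$, choose a complement $C_j$ of $K_j$ in $C$ and put $W_j=W\oplus K_j$. Then
$$
\dim C_j=\operatorname{codim}W_j\le\kappa_j,\qquad K_jD+DK_j\subset U_j,\qquad W_jW_j\subset U_j .
$$
It follows that $U_j=U_{j-1}\oplus E_j$ for some subspace $E_j\subset C_{j-1}S_j+S_jC_{j-1}$. Put $E_0=U_0$. Choose a complement of $U_J$ in $D$, and let $p_j$ be the resulting projection onto $E_j$. Since $W_J=D$, we have $\hat\mu=\sum_{j=0}^Jp_j\hat\mu$.

For $j\ge1$, the bilinear map $p_j\hat\mu$ vanishes on $W_{j-1}\times W_{j-1}$. Hence it has the form
$$
\nu_j(x\otimes y)=\sum_{i=1}^{\kappa_{j-1}}\big(\alpha_i(x)F_i(y)+\alpha_i(y)G_i(x)\big),\qquad\alpha_i\in D^*,\ F_i,G_i\in\mathrm{End}(D).
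$$
We include the $O(\kappa_{j-1}d^2)$ entries of the $\alpha_i,F_i,G_i$ in $y_j$. This gives the first equation of (2.2).

Next, suppose that $E_j$ lies in the span of products $c_is_l$ and $s_lc_i$, where $1\le i\le\kappa$ and $1\le l\le\tau$. For suitable $\lambda_{il},\lambda'_{il}\in D^*$ we have
$$
\langle u,p_j^*\hat\mu(x\otimes y)\rangle=\sum_{i,l}\big(\lambda_{il}(u)\langle c_is_l,xy\rangle+\lambda'_{il}(u)\langle s_lc_i,xy\rangle\big).
$$
The right-hand sides of (2.1) are bilinear in the multiplication operators of $a$ and those of $b$. Substituting them, we express $p_j^*\hat\mu$ as a trilinear function $\theta_j$ of three groups of variables:

- the $2\kappa\tau d$ entries of the $\lambda_{il}$ and $\lambda'_{il}$;
- the $2\kappa d^2$ entries of the left and right multiplications by the $c_i$;
- the $2\tau d^2$ entries of the left and right multiplications by the $s_l$.

For $j=0$, take $\kappa=\tau=t$ and put all three groups into $y_0$. For $j\ge1$, take $\kappa=\kappa_{j-1}$ and $\tau=2^{j+1}t$. Put the first two groups into $y_j$ and the third into $z_j$. Since $\kappa\tau d=O(d^2)=O(2^{-j}d^{5/2})$, all the assertions hold. ∎

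*Proof of Theorem 2.1.* For $n\le3$, apply Lemma 2.2 with all weights equal to $1/2$. So assume $d\ge8$. In the Lie case we may also assume that $\mathcal L$ consists of alternating maps.

Regard $\mu$, the $p_j$, $y_j$, $z_j$, and one further operator $\Gamma\in\mathrm{End}(D)$ as variables. Define the polynomial expressions
$$
\nu=\sum_{j\ge1}p_j\nu_j,\qquad h=\sum_{j\ge1}\nu_j^*\theta_j,\qquad G=p_0^*p_0,\qquad\eta=\theta_0-p_0^*\nu .
$$
Suppose that (2.2) holds and that $G\Gamma G=G$. Then $\hat\mu-\nu=p_0\hat\mu$, $\ \eta=G\hat\mu$ and $h=\nu^*\hat\mu$. Hence $(\hat\mu-\nu)^*(\hat\mu-\nu)=\eta^*\Gamma\eta$, and so
$$
\hat\mu^*\hat\mu=\eta^*\Gamma\eta+h+h^*-\nu^*\nu .\tag{2.3}
$$
Let $Y$ be the closed set defined by (2.2) and by
$$
\mu\in\mathcal L,\qquad G\Gamma G=G,\qquad\ell(\eta^*\Gamma\eta+h+h^*-\nu^*\nu)=0 .
$$
By (2.3), the projection of $Y$ to the coordinate $\mu$ lies in $\mathcal X_n\cap\mathcal L$. It is onto by Lemma 2.4, because every operator $G$ admits some $\Gamma$ with $G\Gamma G=G$. Therefore $\mathrm{irr}(\mathcal X_n\cap\mathcal L)\le\mathrm{irr}\,Y$.

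Assign weights as follows.

| variables | $\mu$ | $p_0,\dots,p_J$ | $y_0,\ \Gamma$ | $y_j\ (j\ge1)$ | $z_j$ |
|---|---|---|---|---|---|
| weight | $1-1/d$ | $1/d$ | $1/7$ | $4^{-j-1}$ | $1-4^{-j}$ |

The entries of $p_0\hat\mu$ and $p_j^*\hat\mu$ have weight at most $1$. Those of $\theta_0$, $\nu$, $\eta$ and $G$ have weight at most $3/7$. For $j\ge1$, the entries of $\theta_j$ and $\nu_j^*\theta_j$ have weight at most $4\cdot4^{-j-1}+1-4^{-j}=1$. Thus all equations of $Y$ have weight at most $1$.

Lemma 2.2 and the inequality $-\log(1-x)\le2x$ for $0\le x\le1/2$ now give
$$
\mathrm{irr}\,Y\le\exp O\Big(d^2\log^2d+d^{5/2}+d^{5/2}\sum_{j\ge1}\big((j+1)2^{-j}+2^j4^{-j}\big)\Big)=\exp O(d^{5/2}).\qquad∎
$$

## 3. Multiplication tables with many isolated representations

This section produces the matrices from which the rigid algebras will be built.

A *table* is a finite set $X$ with a distinguished element $1$ and an equivalence relation $\sim$ on $X\times X$ such that $(1,x)\sim(x,1)$ for all $x$. A *representation* of size $N$ is a map $\rho$ from $X$ to $N\times N$ matrices such that $\rho(1)=1$ and $\rho(x)\rho(y)$ depends only on the class of $(x,y)$. A representation $\rho$ over $\mathbf k$ is *isolated* if

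- only scalar matrices commute with $\rho(X)$, and
- every representation over $R$ that reduces to $\rho$ is conjugate to $\rho$ by a matrix congruent to $1$ modulo $\varepsilon$.

**Theorem 3.1.** *For each odd $m\ge3$ there is a table with $O(m)$ elements that has at least $L(m)$ pairwise non-conjugate isolated representations of size $m^2$. Here $L(m)=2^{3m^5/16}$ in characteristic $0$, and $L(m)=2^{m^{5-o(1)}}$ in characteristic $p>2$.*

Write $m=2r+1$ and $I=\{-r,\dots,r\}$. Rows and columns of matrices are indexed by pairs $u=(u_1,u_2)\in I^2$. Given $\omega:I\times I\to\mathbf k$, consider the following system for the $m^4$ entries of a matrix $Y$:
$$
Y[v,u]=\omega(v_1,u_1)\,\omega(v_2,u_2)\,(Y^2)[u,v]\qquad(u,v\in I^2).\tag{3.1}
$$

**Lemma 3.2.**

1. *In characteristic $0$, for $\omega(i,j)=m^{2i^2+4ij}$, system (3.1) has at least $2^{3m^4/16}$ simple solutions.*
2. *In characteristic $p>2$, for a suitable $\omega$ with values in $\{0,1\}$, it has at least $2^{m^{4-o(1)}}$ simple solutions.*

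*Proof.* The system
$$
\alpha=\beta\gamma,\qquad\beta=\gamma\alpha,\qquad\gamma=\alpha\beta\tag{3.2}
$$
has the solutions $(0,0,0)$ and $(1,1,1)$, with Jacobian determinants $1$ and $-4$. Both are simple in characteristic other than $2$.

1. Substitute $Y[v,u]=m^{|v|^2+2v\cdot u}\,\xi[v,u]$, using the standard scalar product on $\mathbb Z^2$. Then (3.1) becomes
$$
\xi[v,u]=\sum_{w\in I^2}m^{|u+v+w|^2}\,\xi[u,w]\,\xi[w,v].
$$
Reduce these equations modulo a prime divisor $q$ of $m$, which is odd. Call $(v,u)$ admissible if $w=-u-v$ lies in $I^2$. The equation for an admissible pair becomes $\xi[v,u]=\xi[u,w]\xi[w,v]$. For any other pair it becomes $\xi[v,u]=0$.

The admissible pairs split into cycles $(v,u)\mapsto(u,w)\mapsto(w,v)$. Each cycle gives a copy of (3.2), except for the fixed pair $u=v=0$, which gives $\alpha=\alpha^2$. There are $(3r^2+3r+1)^2\ge9m^4/16$ admissible pairs. So we obtain at least $2^{3m^4/16}$ simple solutions over $\mathbb F_q$.

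By Hensel's lemma they lift to distinct simple solutions over $\mathbb Z_q$. Their coordinates are algebraic over $\mathbb Q$, and hence they give distinct simple solutions over $\mathbf k$.

2. By [17], there is a graph on $m$ vertices with $m^{2-o(1)}$ edges in which every edge lies in exactly one triangle. Take $I$ as its vertex set and orient each triangle cyclically. Put $\omega(i,j)=1$ if $i\to j$, and $\omega(i,j)=0$ otherwise.

Write $v\to u$ if $v_1\to u_1$ and $v_2\to u_2$. For all other pairs, (3.1) says $Y[v,u]=0$. If $v\to u$, there is exactly one $w$ with $u\to w\to v$. Thus the remaining equations split into $m^{4-o(1)}$ copies of (3.2). ∎

*Proof of Theorem 3.1.* Let $\Omega$ be the set of tuples $(Y_j)_{j\in I}$ of simple solutions of (3.1). By Lemma 3.2, $|\Omega|\ge L(m)$.

With $e_{ij}$ the usual matrix units, put $E_{ij}=e_{ij}\otimes1$, $F_{ij}=1\otimes e_{ij}$ and $\Delta_i=\sum_j\omega(i,j)E_{jj}$. View a tuple of matrices $(Z_j)_{j\in I}$ as a function $Z_j[u,v]$ of the five arguments $j,u_1,u_2,v_1,v_2$. We use five *moves* $Z\mapsto Z'$. The first four exchange $j$ with $u_1$, $u_2$, $v_1$ or $v_2$. They are characterized by the respective relations
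$$
E_{0i}Z'_j=E_{0j}Z_i,\qquad F_{0i}Z'_j=F_{0j}Z_i,\qquad Z'_jE_{i0}=Z_iE_{j0},\qquad Z'_jF_{i0}=Z_iF_{j0}\qquad(i,j\in I).\tag{3.3}
$$
The fifth move is $Z'_j=\Delta_jZ_j$. It multiplies the function by $\omega(j,u_1)$.

The four exchanges generate all permutations of the five arguments. So there is a sequence of moves, of length independent of $m$, that takes every $Z$ to the tuple $\Phi(Z)$ given by
$$
\Phi(Z)_j[v,u]=\omega(v_1,u_1)\,\omega(v_2,u_2)\,Z_j[u,v].
$$

Let $X$ be the set of the following matrix-valued functions on $\Omega$:

- (a) the constants $0$, $1$, $E_{i0}$, $E_{0i}$, $F_{i0}$, $F_{0i}$ for $i\in I$;
- (b) the constants listed in Table 1 of the Appendix, which include all $\Delta_i$;
- (c) the functions $Y_j$ and $Y_j^2$, and the members of all tuples that occur when our sequence of moves is applied to $(Y_j^2)_j$.

Then $|X|=O(m)$. By (3.1), the last tuple in (c) is $(Y_j)_j$. Declare $(x,y)\sim(x',y')$ if $xy=x'y'$ as functions on $\Omega$. Evaluation at any point of $\Omega$ is a representation of this table.

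The matrices (a) generate the full matrix algebra. Hence any matrix intertwining two of these representations is scalar. So they are pairwise non-conjugate, and each has scalar commutant.

Let $\rho$ be one of them, and let $\rho'$ be a representation over $R$ that reduces to $\rho$. The matrix $\rho'(0)$ is an idempotent reducing to $0$, so it is $0$. The relations
$$
E_{0i}E_{j0}=\delta_{ij}E_{00},\qquad E_{i0}E_{00}=E_{i0},\qquad E_{00}E_{0j}=E_{0j}
$$
show that the products $\rho'(E_{i0})\rho'(E_{0j})$ multiply like matrix units. Their diagonal sum is an idempotent reducing to $1$, so it is $1$. The same holds for $F$, and the two systems commute. Together they define an automorphism of $M_{m^2}(R)$ that is the identity modulo $\varepsilon$. All derivations of a matrix algebra are inner. After a conjugation congruent to $1$, we may therefore assume that $\rho'=\rho$ on (a).

A matrix $Z$ is determined by the products $ZE_{i0}$, and also by the products $E_{0i}Z$. So the relations in Table 1, read from top to bottom, show that $\rho'=\rho$ on (b).

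Relations (3.3) and $Z'_j\cdot1=\Delta_j\cdot Z_j$ are relations of the table. Hence the images under $\rho'$ of consecutive tuples in (c) differ by the prescribed moves. Also $\rho'(Y_j^2)=\rho'(Y_j)^2$. Thus every $\rho'(Y_j)$ solves (3.1) over $R$. It reduces to a simple solution, and so it equals $\rho(Y_j)$. Consequently $\rho'=\rho$ on (c), and $\rho$ is isolated. ∎

## 4. Rigid associative and Lie algebras

We now turn isolated representations into rigid algebras.

**Theorem 4.1.** *For large $n$, the number of isomorphism classes of algebras $A\in\mathcal X_n$ with $H^2(A,A)=0$ is at least $\exp(cn^{5/2})$ in characteristic $0$, where $c>0$ is absolute. It is at least $\exp(n^{5/2-o(1)})$ in characteristic $p>2$. The algebras can be chosen unital in the associative case and solvable in the Lie case.*

A *directed algebra* is a unital associative algebra $A$ with fixed orthogonal idempotents $e_i$ of sum $1$ such that, for a suitable ordering, the spaces $A_{ij}=e_iAe_j$ satisfy $A_{ii}=\mathbf ke_i$ and $A_{ij}=0$ for $i>j$. Put $H=\bigoplus_iA_{ii}$ and $\mathfrak n=\bigoplus_{i<j}A_{ij}$. The centre $Z$ lies in $H$. Let $\mathfrak g(A)=A/Z$ with the commutator bracket. This is a solvable Lie algebra $\mathfrak h\ltimes\mathfrak n$, where $\mathfrak h=H/Z$.

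An isomorphism is *marked* if it preserves every $e_i$. We call a directed algebra *tight* if it satisfies two conditions.

- **(T1)** Every deformation over $R$ in which multiplication by the $e_i$ is unchanged admits a marked isomorphism to $A\otimes R$ that is the identity modulo $\varepsilon$.
- **(T2)** Every derivation vanishing on $H$ equals $\operatorname{ad}h$ for some $h\in H$.

Products of tight algebras are tight. It is immediate that the algebras $\mathbf T_1,\mathbf T_2,\mathbf T_3$ of upper triangular matrices of sizes $1,2,3$ are tight.

Let $\rho$ be a representation of size $N$ of a table $X$. Define an algebra $\Lambda$ with the following basis: orthogonal idempotents $e_0,e_1,e_2$; elements $a_x\in e_0\Lambda e_1$ and $b_x\in e_1\Lambda e_2$ for $x\in X$; and elements $c_C\in e_0\Lambda e_2$ indexed by the classes $C$ of $\sim$. Its multiplication is given by
$$
a_xb_y=c_C\qquad\text{for }(x,y)\in C .
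$$
A right $\Lambda$-module is a triple of spaces $(M_0,M_1,M_2)$ with maps $a_x:M_0\to M_1$ and $b_y:M_1\to M_2$ whose composition depends only on the class of $(x,y)$.

Let $M$ be the direct sum of the modules $V_\rho$, $T$, $P_x$, $Q_y$, $P_{xy}$, $Q_{xy}$, $N_C$ defined in Table 2. Here $P_{xy}$ is a copy of $P_x$, and $Q_{xy}$ is a copy of $Q_y$. For each pair $(x,y)$, with class $C$, there are four homomorphisms, which we call *arrows*:
$$
Q_y\xleftarrow{\ \cong\ }Q_{xy}\xrightarrow{\ \iota_{xy}\ }N_C\xrightarrow{\ \pi_{xy}\ }P_{xy}\xleftarrow{\ \cong\ }P_x .
$$
The outer arrows are the identifications. The arrow $\iota_{xy}$ sends the two basis vectors of $Q_{xy}$ to $n_{xy}$ and $n_2$. The arrow $\pi_{xy}$ sends $n_0$ and $n_{xy}$ to the two basis vectors of $P_{xy}$, and kills the other basis vectors. Note that $\pi_{x'y'}\iota_{xy}=0$ unless $(x',y')=(x,y)$.

Let $B\subset\mathrm{End}_\Lambda(M)$ be spanned by the projections $e_U$ onto the listed summands $U$, the arrows, and the products $\pi_{xy}\iota_{xy}$. It is a subalgebra. Put
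$$
A(\rho)=\begin{pmatrix}B&M\\0&\Lambda\end{pmatrix}.
$$
This algebra is directed with respect to the $e_U$ and $e_0,e_1,e_2$, and its dimension is $3N+O(|X|^2)$. The dimensions of its components $A_{ij}$ depend only on the table and on $N$.

**Lemma 4.2.** *If $\rho$ is isolated, then $A(\rho)$ satisfies (T1).*

*Proof.* Take a deformation as in (T1), and denote its parts by primes. We construct a lift of the standard basis that has the original multiplication table. All rescalings below are by elements of $1+\varepsilon\mathbf k$. We keep the given basis of $T'$.

The actions on the modules $P'_x$ define linear forms on $e_0\Lambda'e_1$. Modulo $\varepsilon$ they form the basis dual to $(a_x)$. Hence there are lifts $a'_x$ that act as zero on $P'_{x'}$ for all $x'\ne x$. Rescale them to act as $1$ on $T'$. In the same way, choose $b'_y$ acting as zero on $Q'_{y'}$ for $y'\ne y$, and $c'_C$ acting as zero on $N'_{C'}$ for $C'\ne C$, all acting as $1$ on $T'$.

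By associativity, lifts of the arrows act as homomorphisms of $\Lambda'$-modules. In particular, $P'_{xy}\cong P'_x$ and $Q'_{xy}\cong Q'_y$.

Fix a class $C$ and a lift $n'_0$. For $(x,y)\in C$, let $n'_{xy}$ be the image under $\iota'_{xy}$ of the basis vector of the middle component of $Q'_{xy}$. These vectors form a basis of the middle component of $N'_C$, and
$$
n'_{xy}b'_{y'}=0\qquad\text{for }y'\ne y .
$$
The map $\pi'_{xy}$ sends $n'_{xy}$ to a generator of the middle component of $P'_{xy}$. It kills every other $n'_{x'y'}$, because $\pi'_{xy}\iota'_{x'y'}$ lies in a component $A'_{ij}$ of rank zero. Also $\pi'_{x'y'}(n'_0a'_x)=\pi'_{x'y'}(n'_0)a'_x=0$ for $x'\ne x$. Therefore, after rescaling the $n'_{xy}$,
$$
n'_0a'_x=\sum_{y:\,(x,y)\in C}n'_{xy}.
$$

The two displayed formulas show that $a'_xb'_y$ acts as zero on $N'_C$ whenever $(x,y)\notin C$. So, for $(x,y)\in C$, the product $a'_xb'_y$ is a multiple of $c'_C$. Comparing the actions on $T'$, we get $a'_xb'_y=c'_C$. Thus $\Lambda'$ has the original multiplication table.

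Put $n'_2=n'_0c'_C$. Then $n'_{xy}b'_y=n'_0a'_xb'_y=n'_2$, so $N'_C$ has its original form. Each module of type $P$ or $Q$ has its original form in the basis consisting of a generator and its image under $a'_x$ or $b'_y$.

In $V'_\rho$, identify the three components by means of $a'_1$ and $b'_1$. Since $(x,1)\sim(1,x)$, the elements $a'_x$ and $b'_x$ then act by the same matrix. These matrices form a representation of $X$ over $R$ that reduces to $\rho$. As $\rho$ is isolated, a simultaneous change of the three bases turns it into $\rho$.

In the chosen bases, each lifted arrow acts as a multiple of the original arrow. For $\iota'_{xy}$ this follows from the choice of $n'_{xy}$. For each of the other arrows, the source is generated by one vector, which is sent to a component of rank one. Rescale the arrows so that they act in the original way, and take the products $\pi'_{xy}\iota'_{xy}$ as the remaining basis vectors. All structure constants are now the original ones. ∎

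**Lemma 4.3.** *Let $\rho$ and $\sigma$ be isolated representations of $X$ of the same size. Then $A(\rho)$ satisfies (T2). If there is a marked isomorphism $A(\rho)\to A(\sigma)$, then $\rho$ and $\sigma$ are conjugate.*

*Proof.* Let $R_0$ be $\mathbf k$ or $R$, and let $\phi:A(\rho)\otimes R_0\to A(\sigma)\otimes R_0$ be a marked isomorphism. After conjugating by a unit of $H\otimes R_0$, we may assume that $\phi$ is the identity on $T$. The element $\phi(a_x)$ acts as zero on $P_{x'}$ for $x'\ne x$ and as $1$ on $T$. So $\phi(a_x)=a_x$, and likewise $\phi(b_y)=b_y$. Thus $\phi$ is the identity on $\Lambda$ and induces a module isomorphism on every listed summand of $M$. Since $a_1$ and $b_1$ act as identity matrices, an isomorphism $V_\rho\to V_\sigma$ is given by one matrix, which conjugates $\rho$ to $\sigma$.

Now let $\sigma=\rho$. Then $\phi$ is a scalar on $V_\rho$, and clearly also on $T$ and on each module of type $P$ or $Q$. On $N_C$ it preserves the image of each $\iota_{xy}$, and hence each $R_0n_{xy}$. The formulas for $n_0a_x$ and $n_{xy}b_y$ then show that it is a scalar on $N_C$ too. A further conjugation by a unit of $H\otimes R_0$ makes $\phi$ the identity on $M\oplus\Lambda$. It is then the identity on $B$, which acts faithfully on $M$.

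So every marked automorphism is a conjugation by a unit of $H\otimes R_0$. Apply this to $1+\varepsilon\delta$, where $\delta$ is a derivation vanishing on $H$, and write the unit as $h_0(1+\varepsilon h)$. Reduction modulo $\varepsilon$ shows that $h_0$ is central. Hence $\delta=\operatorname{ad}h$. ∎

**Lemma 4.4.** *If $A$ is tight, then $H^2(A,A)=0$. If moreover $\operatorname{char}\mathbf k\ne2$ and $\mathfrak g=\mathfrak g(A)$, then $H^i(\mathfrak g,\mathfrak g)=0$ for $i=0,1,2$.*

*Proof.* A deformation of $A$ over $R$ is unital, and the orthogonal idempotents $e_i$ lift to it. So it is equivalent to a deformation as in (T1), and hence is trivial. This proves the first assertion.

The subalgebra $\mathfrak h$ acts diagonally on the cochains of $\mathfrak g$ and trivially on cohomology. Hence the cohomology is computed by the invariant cochains. As in [9], these form the complex $\bigwedge\mathfrak h^*\otimes C^*(\mathfrak n,\mathfrak g)^{\mathfrak h}$, with zero differential on the first factor. It suffices to prove that the second factor has no cohomology in degrees $0,1,2$.

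Let $\chi_i$ be the coordinates on $H$. The nonzero spaces $A_{ij}$ with $i<j$ have the distinct nonzero weights $\chi_i-\chi_j$. Since $\operatorname{char}\mathbf k\ne2$, the sum of the weights of $A_{ij}$ and $A_{kl}$ can be a weight of $\mathfrak g$ only if $j=k$ or $l=i$.

In degree $0$, an element of $\mathfrak h$ commuting with $\mathfrak n$ is zero. An invariant $1$-cocycle preserves each $A_{ij}$. Since $[a,b]=ab$ for $a\in A_{ij}$ and $b\in A_{jk}$ with $i<j<k$, it extends by zero on $H$ to a derivation of $A$. By (T2) it is a coboundary.

Let $f$ be an invariant $2$-cocycle. For $a\in A_{ij}$ and $b\in A_{jk}$ with $i<j<k$, we have $f(a,b)\in A_{ik}$. Put $a\star b=ab+\varepsilon f(a,b)$ for such elements, and leave all other products unchanged. On $\mathfrak n$, the commutator of $\star$ is $[\,,]+\varepsilon f$. Its Jacobi identity on $A_{ij}\times A_{jk}\times A_{kl}$ is exactly the associativity of $\star$. By (T1), this deformation is trivialized by a map preserving all $A_{ij}$. Hence $f$ is the coboundary of an invariant cochain. ∎

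**Lemma 4.5.** *Consider a family of directed algebras with the same dimensions $\dim A_{ij}$, no two of which admit a marked isomorphism. Each isomorphism class contains at most $(\dim A)!$ members of the family. If $\operatorname{char}\mathbf k\ne2$, then at most $(\dim\mathfrak g(A))!$ members give any one isomorphism class of Lie algebras $\mathfrak g(A)$.*

*Proof.* By the Wedderburn–Malcev theorem, every commutative semisimple subalgebra of $A$ is conjugate to a subalgebra of $H$. So any isomorphism $A'\to A$ can be adjusted to permute the fixed idempotents. Two members that map to $A$ with the same permutation admit a marked isomorphism. This proves the first assertion.

Let $\phi:\mathfrak g(A')\to\mathfrak g(A)$ be an isomorphism, and let $H_1\subset A$ be the preimage of $\phi(\mathfrak h')$. Then $\dim H_1=\dim H$ and $[H_1,H_1]\subset Z\cap\mathfrak n=0$. An element of $H_1$ acts diagonally on $\mathfrak g(A)$. Its nilpotent part $x$ therefore satisfies $[x,A]\subset Z\cap\mathfrak n=0$, whence $x\in Z$ and $x=0$.

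Thus $H_1$ is conjugate to $H$, and we may assume that $\phi(\mathfrak h')=\mathfrak h$. Then $\phi$ permutes the nonzero weight spaces $A_{ij}$ with $i<j$. If two members give the same permutation, we obtain an isomorphism of their Lie algebras that preserves every such $A_{ij}$. Its restriction to $\mathfrak n$ preserves the associative product, and so extends to a marked isomorphism. ∎

*Proof of Theorem 4.1.* Take the representations $\rho$ from Theorem 3.1. The algebras $A(\rho)$ have dimension at most $C_0m^2$ for an absolute constant $C_0$. By Lemmas 4.2 and 4.3, they are tight, and no two of them admit a marked isomorphism. Let $m$ be the largest odd integer with $C_0m^2\le n-4$.

In the associative case, take the product of each $A(\rho)$ with copies of $\mathbf T_1$ so that the dimension becomes $n$. In the Lie case, take the product with copies of $\mathbf T_2$ and $\mathbf T_3$ so that the associated Lie algebra has dimension $n$. This is possible because $\dim\mathfrak g(\mathbf T_2)=2$, $\dim\mathfrak g(\mathbf T_3)=5$, and every integer at least $4$ is a sum of twos and fives. We use the same factors for all $\rho$.

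Lemmas 4.4 and 4.5 give at least $L(m)/n!$ isomorphism classes of $n$-dimensional algebras with vanishing $H^2$. Since $m=\Theta(\sqrt n)$ and $\log n!=O(n\log n)$, the theorem follows. ∎

Theorems 2.1 and 4.1 together prove the Main Theorem.

## 5. Subvarieties

Finally, we apply the two bounds to some related varieties.

**Corollary 5.1.** *In every characteristic, each of the following has at most $\exp O(n^{5/2})$ irreducible components:*

1. *the varieties of $n$-dimensional unital, commutative, or nilpotent associative algebras;*
2. *the varieties of $n$-dimensional solvable or nilpotent Lie algebras;*
3. *the Hilbert scheme of $n$ points in $\mathbb A^N$, uniformly in $N$.*

*For unital associative algebras and for solvable Lie algebras, the lower bounds of the Main Theorem hold as well.*

*Proof.* Commutativity is a linear condition on the structure constants. Having a given vector as unit is an affine condition. Nilpotency and solvability become linear conditions once a suitable complete flag of $V$ is fixed. Thus each variety in (1) and (2) is the image of $GL(V)\times(\mathcal X_n\cap\mathcal L)$ for some affine subspace $\mathcal L$. Since $GL(V)$ is irreducible, Theorem 2.1 applies.

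For (3), let $\mathcal L$ consist of the commutative structures with a fixed unit. The pairs formed by an algebra and an $N$-tuple of its generators constitute an open subset of $(\mathrm{Ass}_n\cap\mathcal L)\times V^N$, and this subset maps onto the Hilbert scheme.

The last assertion follows from Theorem 4.1. ∎

Our rigid algebras are neither commutative nor nilpotent, and we do not know whether the exponent $5/2$ is exact for those subvarieties. We also do not know whether $n^{-5/2}\log\mathrm{irr}\,\mathcal X_n$ has a limit.

## Appendix A. Tables

**Table 1.** The constants used in the proof of Theorem 3.1. Numbers stand for scalar matrices. Each relation is taken for all indices for which its terms belong to the list.

| constants | relations that determine them |
|---|---|
| *Characteristic $0$* | |
| $g=\sum_iE_{0i}$ | $g\cdot E_{i0}=E_{00}\cdot1$ |
| $h=\sum_iE_{i0}$ | $E_{0i}\cdot h=E_{00}\cdot1$ |
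| $mE_{00}$ | $(mE_{00})\cdot1=g\cdot h$ |
| $m$ | $m\cdot E_{i0}=E_{i0}\cdot(mE_{00})$ |
| $m^l$ for $-2m\le l\le2m$ | $m^{l+1}\cdot1=m^l\cdot m$ |
| $m^{2i^2}$ for $0\le i\le r$ | $m^{2(i+1)^2}\cdot1=m^{2i^2}\cdot m^{4i+2}$ |
| $K=\sum_jm^{4j}E_{jj}$ | $K\cdot E_{j0}=m^{4j}\cdot E_{j0}$ |
| $K^i$ for $i\in I$ | $K^{i+1}\cdot1=K^i\cdot K$ |
| $\Delta_i$ for $i\in I$ | $\Delta_i\cdot1=m^{2i^2}\cdot K^i$ |
| *Characteristic $p>2$* | |
| $\Delta_i$ for $i\in I$ | $\Delta_i\cdot E_{j0}=\omega(i,j)\cdot E_{j0}$, where $\omega(i,j)\in\{0,1\}$ |

**Table 2.** The summands of $M$ in Section 4. The indices $x,y$ run over $X$, and $C$ runs over the classes of $\sim$. Matrices act on row vectors.

| module | $(M_0,M_1,M_2)$ | action of $a_z$ | action of $b_z$ |
|---|---|---|---|
| $V_\rho$ | $(\mathbf k^N,\mathbf k^N,\mathbf k^N)$ | $\rho(z)$ | $\rho(z)$ |
| $T$ | $(\mathbf k,\mathbf k,\mathbf k)$ | $1$ | $1$ |
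| $P_x$ and $P_{xy}$ | $(\mathbf k,\mathbf k,0)$ | $\delta_{xz}$ | $0$ |
| $Q_y$ and $Q_{xy}$ | $(0,\mathbf k,\mathbf k)$ | $0$ | $\delta_{yz}$ |
| $N_C$ | $\big(\mathbf kn_0,\ \bigoplus_{(x,y)\in C}\mathbf kn_{xy},\ \mathbf kn_2\big)$ | $n_0a_z=\sum_{y:\,(z,y)\in C}n_{zy}$ | $n_{xy}b_z=\delta_{yz}n_2$ |
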